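\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmpl}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\T}{\mathcal T}
\newcommand{\DD}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}

\begin{document}
\title{Sectional curvature and displacement convexity on collapsed limits}
\author{Claude}
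\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $n$-manifolds with sectional curvature at least $\kappa$ collapse to a possibly singular space of dimension $m$, with limit measure $\rho\,\mathcal H^m$, and put $q=n-m$. We prove that $\rho^p\,\mathcal H^m$ satisfies the curvature-dimension condition $\CD((m-1+pq)\kappa,\,m+pq)$ for every $0\le p\le3$, and that the exponent $3$ is optimal. The cases $p=0$ and $p=1$ are known, and nothing beyond $p=1$ holds under a Ricci curvature bound. The main step is an intrinsic dimensional Heintze--Karcher inequality for the limit measure. As applications, we improve the curvature-dimension constant of the limit measure itself, and we show that in each even dimension complex projective space has the largest volume among smooth collapsed limits of manifolds with sectional curvature at least one.
\end{abstract}
\maketitle

\section{Introduction and main results}

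\subsection{Background}
Displacement convexity of entropy is useful in geometry largely because it passes to limits in which the dimension drops. Throughout, $(M_i,o_i)$ are complete pointed $n$-dimensional Riemannian manifolds without boundary with
\[
\sec_{M_i}\ge\kappa .
\]
Each carries a constant multiple $\mu_i$ of its volume measure, and the sequence converges in the pointed measured Gromov--Hausdorff sense to $(X,d,\mu)$, with $\mu\neq0$. Then $X$ is an Alexandrov space of curvature at least $\kappa$ \cite{BGP}. We assume that its dimension $m$ satisfies $2\le m<n$, and write
\[
q:=n-m,\qquad \m:=\mathcal H^m,\qquad \mu=\rho\,\m .
\]
The density $\rho$ records the normalized volume of the collapsing fibers. It goes back to Fukaya \cite{Fu}, and it governs the limit of the Laplace spectrum \cite{CC}. Two convexity statements are known.

\begin{thm}[\cite{Pet11,ZZ10,LV,St}]\label{thm:known}
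The space $(X,d,\m)$ satisfies $\CD((m-1)\kappa,m)$, and the space $(X,d,\mu)$ satisfies $\CD((n-1)\kappa,n)$.
\end{thm}

The second statement uses only the Ricci curvature of $M_i$, and for Ricci curvature there is nothing to add. Indeed, Lott \cite[Theorem 3]{Lo} showed that for $q\ge2$, every smooth closed weighted $m$-manifold satisfying $\CD(K,m+q)$ is a limit of $(m+q)$-manifolds with $\Ric\ge K$. This leaves the following question.
\begin{center}
\emph{Does a sectional curvature bound impose more convexity on the limit measure?}
\end{center}
On a smooth manifold, sectional curvature has been characterized through optimal transport by Ketterer and Mondino \cite{KM}, using lower-dimensional measures, and by Aishwarya, Rotem and Shenfeld \cite{ARS}, using matrix displacement convexity of an entropy tensor. See \cite{LW} for intermediate Ricci curvature and \cite{Se} for work on Alexandrov spaces. Restrictions on the metric and topology of $X$ were found in \cite{PWZ,Ka}. We know of no earlier curvature inequality for $\rho$ beyond Theorem \ref{thm:known}.

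\subsection{The cube of the density}
Our main result answers the question with the optimal exponent. No regularity of $X$ is assumed.

\begin{thm}\label{thm:main}
For every $p\in[0,3]$, the space $(X,d,\rho^p\m)$ satisfies
\[
\CD\big((m-1+pq)\kappa,\ m+pq\big).
\]
\end{thm}

For $\kappa=0$ and $p=3$, this says in particular that the scalar functional
\[
3\Ent_\mu-2\Ent_\m
\]
is displacement convex. When $X$ and $f=-\log\rho$ are smooth, the case $p=3$ reads
\begin{equation}\label{eq:smooth}
\Ric_X+3\Hess f-\tfrac3q\,df\otimes df\ \ge\ (m-1+3q)\kappa .
\end{equation}
The number $3$ is the one in O'Neill's formula, and in Wilking's transversal Jacobi equation \cite{Wi}. For a circle-invariant metric with $\sec\ge0$ and orbits of length $\rho$, O'Neill's formulas give $\Ric_X(v,v)\ge3|A_v|^2$ and $\Hess\rho(v,v)\le|A_v|^2\rho$, where $A$ is the integrability tensor. Eliminating $A$ gives \eqref{eq:smooth}. A general collapse comes with no Riemannian submersion and no tensor $A$, and our proof uses neither.

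\begin{exmpl}[The exponent is optimal]\label{ex:screw}
Divide $\mathbb C\times\R$ by the screw motion $(z,t)\mapsto(e^{\sqrt{-1}/i}z,t+1/i)$. These flat manifolds converge to the plane with metric $dr^2+\frac{r^2}{1+r^2}d\vartheta^2$ and density $\rho=\sqrt{1+r^2}$. At the origin, $\Ric+p\Hess f=(3-p)g$. So $\rho^p\m$ fails even $\CD(0,\infty)$ when $p>3$. Products with $\R^{m-2}$ and shrinking flat tori give the same conclusion for all $m\ge2$ and $q\ge1$.
\end{exmpl}

\begin{exmpl}[Ricci curvature does not suffice]
Take the unit sphere $S^2$ with $f=x_3/2$. It satisfies $\CD(1/4,2+q)$ for $q\ge2$, so by Lott's theorem it is a limit of manifolds with positive Ricci curvature. It also has positive sectional curvature. Yet $\Ric+3\Hess f<0$ at the north pole, so it is not a limit of manifolds with $\sec\ge0$ in any fixed dimension.
\end{exmpl}

Theorem \ref{thm:main} also improves the functional inequalities for $\mu$ itself. The limit measure inherits two thirds of any curvature that $X$ gains in the collapse.

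\begin{cor}\label{cor:gain}
If $(X,d,\m)$ satisfies $\CD(K_0,m)$, then $(X,d,\mu)$ satisfies $\CD(K,n)$ with
\[
K=(n-1)\kappa+\tfrac23\big(K_0-(m-1)\kappa\big).
\]
If $K>0$, then $\liminf_i\lambda_1(M_i)\ge\frac n{n-1}K$.
\end{cor}

The constant $K$ is attained by the lens spaces $S^{2\ell+1}/\mathbb Z_i\to\mathbb{CP}^\ell$, where $K=K_0=2\ell+2$.

\subsection{An intrinsic dimensional Heintze--Karcher inequality}
Let $\sn$ and $\cs$ solve $y''+\kappa y=0$ with $\sn0=0$, $\sn'0=1$ and $\cs=\sn'$. For a vector $v$, put
\[
C(v):=\cs|v|,\qquad S(v):=\frac{\sn|v|}{|v|}.
\]
Write $\log_zy\in T_zX$ for the initial velocity of the shortest geodesic $[0,1]\to X$ from $z$ to $y$. When $\kappa>0$, only vectors with $|v|<\pi/\sqrt\kappa$ are considered.

\begin{thm}\label{thm:HK}
For almost every $z\in X$ there is a vector $h\in T_zX\cong\R^m$ such that
\begin{equation}\label{eq:HK}
(\log_z)_\#\mu\ \le\ \rho(z)\,\big(C(v)+S(v)\ip hv\big)_+^{q}\,S(v)^{m-1}\,dv .
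\end{equation}
\end{thm}

The right-hand side is the Heintze--Karcher bound \cite{HK} for tubes around a $q$-dimensional submanifold of volume $\rho(z)$ and mean curvature vector $-h$. Here it holds with no fiber in sight. The proof transports a thin neighborhood of the fiber, in the spirit of \cite{BE,Wa}. Sectional curvature enters through a Jacobian bound which, for $\kappa=0$, is the integrated trace of the matrix displacement convexity of \cite{ARS}. It lets us weight the $m$ surviving directions and the $q$ collapsing directions differently.

\begin{thm}\label{thm:vol}
Let $\kappa=1$, and suppose that $X$ is a closed Riemannian manifold. Then
\[
\vol(X)\ \le\ \frac{\vol(S^n)}{\vol(S^{n-m})}\ \le\ \frac{\vol(S^{m+1})}{2\pi}.
\]
If the first inequality is an equality, then $X$ is a simply connected compact rank one symmetric space of diameter $\pi/2$.
\end{thm}

Both inequalities are equalities for the lens spaces above. The theorem fails under $\Ric\ge n-1$: for $n\ge4$, the products $S^2((n-1)^{-1/2})\times S^{n-2}(\varepsilon)$ converge to a sphere with twice the permitted area. For Riemannian submersions, the related bound $\operatorname{diam}X\le\pi/2$ appears in \cite{CG}.

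\begin{rem}
These results are necessary conditions on $(X,d,\mu)$. We do not prove a converse like Lott's.
\end{rem}

\subsection*{Organization of paper}
Section \ref{sec:prelim} collects the results we quote and the Jacobian bound. Theorem \ref{thm:HK} is proved in Section \ref{sec:HK}, Theorem \ref{thm:main} and Corollary \ref{cor:gain} in Section \ref{sec:CD}, and Theorem \ref{thm:vol} in Section \ref{sec:vol}.

\section{Preliminaries}\label{sec:prelim}
We put $k:=m-1$ and let $\omega_m$ be the volume of the unit ball of $\R^m$. Geodesics are minimizing.

\subsection{Preliminaries of Alexandrov geometry}\label{subsec:alex}
The following facts are in \cite{BGP,OS,Pet98}. Geodesics in $X$ do not branch. Almost every point $z$ is \emph{regular}, meaning that $T_zX=\R^m$. At such a point the blow-ups of $\m$ converge to Lebesgue measure. A geodesic between regular points consists of regular points. Locally Lipschitz functions are differentiable almost everywhere.

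For each $z$, the set $R_z$ of points $y\ne z$ joined to $z$ by a unique geodesic has full measure. On $R_z$ the map $\log_z$ is continuous and injective, and its inverse is Lipschitz on bounded sets.

A locally semiconcave function on an Alexandrov space is a difference of convex functions in Perelman's charts. At almost every point $x$ it has a second-order Taylor expansion in the coordinates $\log_x$. The trace $\Delta$ of the resulting Hessian is the density of the absolutely continuous part of its distributional Laplacian \cite{Per,AB,ZZ12}. This applies to distance functions from closed sets, and to $d$ on $X\times X$ away from the diagonal.

By Theorem \ref{thm:known}, both $\mu$ and $\m$ have the measure contraction property. Two such measures on a non-branching space are mutually absolutely continuous \cite{Ke}. Hence $0<\rho<\infty$ almost everywhere.

\subsection{Preliminaries of optimal transport}
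A \emph{ray} of a $1$-Lipschitz function $\phi$ is a maximal unit-speed geodesic along which $\phi$ increases at unit speed. We use four known results.

\begin{enumerate}[(P1)]
\item \cite{CaMo} Suppose that $(X,d,\m)$ satisfies $\CD(K,m)$. Then the rays of $\phi$ partition their union up to a null set, and $\m$ disintegrates along them. In the interior of almost every ray the density $J$ is positive and locally Lipschitz, and
\begin{equation}\label{eq:needle}
(\log J)''+\frac{((\log J)')^2}{N-1}\le-K
\end{equation}
in distributions, with $N=m$.
\item \cite{CaMo} If $\phi$ is the distance from a closed set, then $\Delta\phi=(\log J)'$ almost everywhere outside that set.
\item \cite{CaMi,Li} Suppose that a locally finite measure of full support on $X$ disintegrates along the rays of every $1$-Lipschitz function, with densities satisfying \eqref{eq:needle}. Then it satisfies $\CD(K,N)$.
\item \cite{Gi} Let $G$ be a bounded Lipschitz function on a finite-dimensional $\mathsf{RCD}$ space, such as $X\times X$, whose distributional Laplacian is bounded above. Let $\varepsilon>0$. Then there is $c>0$ such that, for every compact set $B$, the minimizers of the functions $G+\frac\varepsilon2d^2(\cdot,z)$ with $z\in B$ fill a set whose measure is at least $c$ times that of $B$.
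\end{enumerate}

For regular $x$, write $\m=A(x,y)\,dr\,de$ in the polar coordinates $\log_xy=re$, and set
\begin{equation}\label{eq:L}
L(x,y):=\log\frac{\sn^kr}{A(x,y)} .
\end{equation}
Apply (P1) to $d(x,\cdot)$. Along almost every ray from $x$, the function $L$ is locally Lipschitz, nonnegative and nondecreasing. It tends to $0$ as $r\to0$, because $\m$ has density one at $x$.

\subsection{The Jacobian bound}
For $v\ne0$, let $D(v)$ be the endomorphism equal to $1$ on $\R v$ and to $C(v)/S(v)$ on $v^\perp$.

\begin{lem}\label{lem:jac}
Let $M$ be a complete $n$-manifold with $\sec\ge\kappa$, and let $\nu$ be a multiple of its volume measure. Let $\psi$ be a smooth compactly supported probability density, and let $E$ be a compact set of positive measure disjoint from the support of $\psi$. Let $\exp\nabla\theta$ be the optimal map from $\psi\nu$ to $\nu|_E/\nu(E)$. If $\kappa>0$, assume that $|\nabla\theta|$ stays away from $\pi/\sqrt\kappa$. Then, for every smooth field $Q$ of positive definite symmetric endomorphisms,
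\begin{multline}\label{eq:jac}
\log\nu(E)\le\int\psi\Big[-\log\psi+(n-1)\log S(\nabla\theta)+\Tr\big(QD(\nabla\theta)\big)-n-\log\det Q\Big]d\nu\\
-\int\ip{\dv(\psi Q)}{\nabla\theta}\,d\nu .
\end{multline}
\end{lem}

\begin{proof}
By \cite{CMS}, the potential $\theta$ is locally semiconvex. At $\psi\nu$-almost every $x$, with image $y$,
\[
\psi(x)\,\nu(E)=\det\big(d(\exp_x)_{\nabla\theta}\big)\,\det\big(\Hess\theta+\Hess\tfrac12d_y^2\big),
\]
and the last matrix is positive semidefinite. By Bishop's comparison, the first determinant is at most $S(\nabla\theta)^{n-1}$. By Hessian comparison, $\Hess\frac12d_y^2\preceq D(\nabla\theta)$. Take logarithms and apply
\[
\log\det B\le\Tr(QB)-n-\log\det Q
\]
to $B=\Hess\theta+D(\nabla\theta)$. Then integrate against $\psi\nu$. The singular part of the distributional Hessian of $\theta$ is nonnegative, so $\int\psi\Tr(Q\Hess\theta)\,d\nu\le-\int\ip{\dv(\psi Q)}{\nabla\theta}\,d\nu$.
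\end{proof}

\section{The intrinsic dimensional Heintze--Karcher inequality}\label{sec:HK}
We realize the convergence $M_i\to X$ inside one proper metric space. We pass to subsequences freely, since this does not change $(X,d,\mu)$.

\subsection{Horizontal and vertical directions}
Fix a countable dense set $\mathcal A\subset X$. For $a\in\mathcal A$, choose $a_i\in M_i$ converging to $a$. Greene--Wu smoothing \cite{GW} of $d(a_i,\cdot)$ gives smooth $(1+1/i)$-Lipschitz functions $b_i^a$ that converge locally uniformly to $d(a,\cdot)$. Their Hessians are bounded above, uniformly in $i$, on bounded sets away from $a$.

Call $z\in X$ \emph{generic} if it is regular and $\mathcal A\subset R_z$. Almost every point is generic. At a generic $z$, each $d(a,\cdot)$ is differentiable, with gradient $\xi^a=-\log_za/|\log_za|$. These vectors are dense in the unit sphere of $T_zX$.

\begin{lem}\label{lem:grad}
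Let $z$ be generic. Suppose that points $x_i,y_i\in M_i$ converge to $z$ and to $y\in R_z$. Let $V_i$ be the initial velocity of a geodesic $[0,1]\to M_i$ from $x_i$ to $y_i$. Then, for $a,a'\in\mathcal A$,
\[
\ip{\nabla b_i^a(x_i)}{V_i}\to\ip{\xi^a}{\log_zy},\qquad \ip{\nabla b_i^a}{\nabla b_i^{a'}}(x_i)\to\ip{\xi^a}{\xi^{a'}}.
\]
\end{lem}

\begin{proof}
The geodesics $\gamma_i$ converge to the geodesic from $z$ to $y$. For small $t$, the Hessian bound gives
\[
\ip{\nabla b_i^a}{V_i}\ge t^{-1}\big(b_i^a(\gamma_i(t))-b_i^a(x_i)\big)-O(t).
\]
Letting $i\to\infty$ and then $t\to0$, we get $\liminf\ip{\nabla b_i^a}{V_i}\ge\ip{\xi^a}{\log_zy}$.

Since $z$ is regular, there is $y'\in R_z$ whose direction makes an angle greater than $\pi-\varepsilon$ with that of $y$. Angles are lower semicontinuous, by Toponogov's theorem. So the corresponding vectors $V_i'$ eventually make an angle greater than $\pi-\varepsilon$ with $V_i$. The lower bound for $V_i'$ therefore gives the matching upper bound for $V_i$, up to $O(\varepsilon)$. This proves the first claim.

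Taking $y=a'$ shows that $\nabla b_i^{a'}(x_i)+V_i/|V_i|\to0$, and the second claim follows.
\end{proof}

Consider a tuple $a_1,\dots,a_m\in\mathcal A$ and a ball $B$ with center in $\mathcal A$ and rational radius. Call them \emph{admissible} if the closure of $2B$ avoids the $a_j$ and, for all large $i$, the Gram matrix of the vectors $\nabla b_i^{a_j}$ is at least $\frac12\mathrm{Id}$ on $2B\cap M_i$. There are countably many admissible choices. By Lemma \ref{lem:grad}, their balls cover the generic points.

Fix an admissible choice. Let $\Pi_i$ be the orthogonal projection onto the orthogonal complement of the vectors $\nabla b_i^{a_j}$. It is smooth and has rank $q$. For a constant $\Lambda$ independent of $i$,
\[
|\dv\Pi_i|\le\Lambda\sum_j|\Hess b_i^{a_j}|\le\Lambda^2\sum_j\big(\Lambda-\Delta b_i^{a_j}\big),
\]
where the second step uses the upper Hessian bound. Integrating against a Lipschitz cutoff shows that the measures $|\dv\Pi_i|\,\mu_i$ have bounded mass on $B$. After a diagonal extraction they converge there to a finite measure $\tau$, for every admissible choice.

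Almost every $z$ is generic, lies in an admissible ball, is a Lebesgue point of $\rho$ with $0<\rho(z)<\infty$, and satisfies
\begin{equation}\label{eq:tau}
\limsup_{\delta\to0}\delta^{-m}\tau(B(z,\delta))<\infty .
\end{equation}
We fix such a $z$. The vectors $\xi^{a_j}$ form a basis of $T_zX$. We lift $v=\sum_jc_j\xi^{a_j}$ to the vector field $v^{(i)}:=\sum_jc_j\nabla b_i^{a_j}$, so that $\Pi_iv^{(i)}=0$. In the setting of Lemma \ref{lem:grad}, expanding the squares gives
\begin{equation}\label{eq:lift}
|v^{(i)}(x_i)|\to|v|,\qquad \big|V_i-(\log_zy)^{(i)}(x_i)\big|\to0 .
\end{equation}

\begin{lem}\label{lem:source}
Along a subsequence, there are numbers $\delta_i\to0$ and smooth probability densities $\psi_i$ on $(M_i,\mu_i)$, whose supports converge to $z$, with the following properties. There are $\Lambda<\infty$ and $h\in T_zX$ such that, for all $v\in T_zX$:
\begin{enumerate}[(i)]
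\item $\Pi_i\nabla\psi_i=0$;
\item $-\int\psi_i\log\psi_i\,d\mu_i-m\log\delta_i\to\log(\rho(z)\omega_m)$;
\item $\delta_i\int|\nabla\psi_i|\,d\mu_i\to m$ and $\delta_i\int\ip{\nabla\psi_i}{v^{(i)}}\,d\mu_i\to0$;
\item $\int\psi_i|\dv\Pi_i|\,d\mu_i\le\Lambda$ and $-\int\psi_i\ip{\dv\Pi_i}{v^{(i)}}\,d\mu_i\to q\ip hv$.
\end{enumerate}
\end{lem}

\begin{proof}
Define $\zeta_i:M_i\to T_zX$ by $\ip{\xi^{a_j}}{\zeta_i}=b_i^{a_j}-d(a_j,z)$ for $j=1,\dots,m$. These maps converge to a map $\zeta$ with $\zeta(x)=\log_zx+o(d(x,z))$. By Lemma \ref{lem:grad}, as $x_i\to z$ we have $d\zeta_i\,d\zeta_i^{\,*}\to\mathrm{Id}$ and $d\zeta_i(v^{(i)})\to v$ at $x_i$.

Let $\Psi\le2/\omega_m$ be a smooth probability density supported in the unit ball of $T_zX$. Let $\psi$ be the probability density that is proportional to $\Psi(\zeta_i/\delta)$ on $B(z,2\delta)\cap M_i$ and vanishes elsewhere. It is smooth when $\delta$ is small and $i$ is large in terms of $\delta$, and it satisfies (i).

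Let $i\to\infty$ and then $\delta\to0$. The blow-ups of $\mu$ at $z$ converge to $\rho(z)$ times Lebesgue measure. So the normalizing constant is asymptotic to $\rho(z)\delta^m$, and the three quantities in (ii) and (iii) tend to
\[
\log\rho(z)-\int\Psi\log\Psi,\qquad \int|\nabla\Psi|,\qquad \int\ip{\nabla\Psi}{v}=0 .
\]
By \eqref{eq:tau}, the first integral in (iv) is eventually bounded by a constant independent of $\Psi$.

Now let $\Psi$ approach the normalized indicator of the unit ball, with $\int|\nabla\Psi|\to m$, and take a diagonal sequence. The linear functionals in (iv) are bounded, so they converge along a further subsequence. Their limit defines $h$.
\end{proof}

\subsection{Main result}

\begin{proof}[Proof of Theorem \ref{thm:HK}]
Take $z$ and $h$ as above. Fix $v_0\ne0$ and a small $\eta>0$. Let $K\subset R_z$ be compact, with $\mu(K)>0$ and $\log_zK\subset B(v_0,\eta)$. Let $E_i\subset M_i$ be the closed $\varepsilon_i$-neighborhood of $K$, where $\varepsilon_i\to0$ so slowly that $\liminf\mu_i(E_i)\ge\mu(K)$.

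For a fixed $\beta>0$, apply Lemma \ref{lem:jac} to $\psi_i$ and $E_i$, with
\[
Q_i:=\alpha_i(\mathrm{Id}-\Pi_i)+\beta\,\Pi_i,\qquad\alpha_i:=\delta_i/\eta .
\]
Write $V_i=\nabla\theta_i$. By \eqref{eq:lift} and the compactness of $K$, uniformly for $\psi_i\mu_i$-almost all points,
\begin{equation}\label{eq:V}
|V_i-v_0^{(i)}|\le\eta+o(1),\qquad|\Pi_iV_i|=o(1).
\end{equation}
Let $S_\eta$ and $c_\eta$ be the suprema of $S$ and of $C/S$ on $B(v_0,\eta)$. Since $\alpha_i\to0$, it follows that
\[
S(V_i)\le S_\eta+o(1),\qquad\Tr\big(Q_iD(V_i)\big)\le\beta qc_\eta+o(1),\qquad\det Q_i=\alpha_i^m\beta^q .
\]
By Lemma \ref{lem:source}(i),
\[
\dv(\psi_iQ_i)=\alpha_i\nabla\psi_i+(\beta-\alpha_i)\psi_i\dv\Pi_i .
\]
Write $V_i=v_0^{(i)}+(V_i-v_0^{(i)})$. Then \eqref{eq:V} and Lemma \ref{lem:source}(iii),(iv) give
\[
-\int\ip{\dv(\psi_iQ_i)}{V_i}\,d\mu_i\le m+\beta q\ip h{v_0}+\beta\Lambda\eta+o(1).
\]
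Insert these estimates and Lemma \ref{lem:source}(ii) into \eqref{eq:jac}. The terms $m\log\delta_i$ cancel. With $t_\eta:=c_\eta+\ip h{v_0}+\Lambda\eta/q$, we obtain
\[
\log\mu(K)\le\log\big(\rho(z)\omega_m\eta^m\big)+(n-1)\log S_\eta+q\,(\beta t_\eta-1-\log\beta).
\]
Taking the infimum over $\beta>0$ and the supremum over $K$,
\[
(\log_z)_\#\mu\,\big(B(v_0,\eta)\big)\le\omega_m\eta^m\,\rho(z)\,S_\eta^{n-1}\,(t_\eta)_+^q .
\]
Let $\eta\to0$. At every $v_0\neq0$, the upper density of $(\log_z)_\#\mu$ is at most
\[
\rho(z)\,S(v_0)^{n-1}\Big(\frac{C(v_0)}{S(v_0)}+\ip h{v_0}\Big)_+^q ,
\]
which is the density in \eqref{eq:HK}. The differentiation theorem for measures completes the proof.
\end{proof}

\section{Displacement convexity for the cube of the density}\label{sec:CD}
Put $w:=\log\rho$ and $u:=\rho^{1/q}$. In polar coordinates $\log_xy=re$, Theorem \ref{thm:HK} says that for almost every pair $(x,y)$,
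\begin{equation}\label{eq:point}
u(y)\,e^{-L(x,y)/q}\le u(x)\big(\cs r+\ip{h(x)}e\sn r\big).
\end{equation}
The vectors $h(x)$ with this property form a closed convex set. We choose the one of least norm, which depends measurably on $x$.

On a smooth manifold with $\kappa=0$, we have $L=\frac16\Ric(e,e)r^2+O(r^3)$, and \eqref{eq:point} gives \eqref{eq:smooth} by Taylor expansion. The singular case takes two further steps. We first replace the Taylor expansion by an averaging argument along almost every geodesic. The rays of a given function form a null set of geodesics, so we then reach them by perturbation. This second step follows the scheme of Petrunin and of Zhang and Zhu \cite{Pet11,ZZ12}.

\subsection{Second variation along almost every geodesic}
For almost every pair $(x,y)$, the function $d$ has a Hessian at $(x,y)$. Let $B_x,B_y$ be its diagonal blocks and $M:T_yX\to T_xX$ its mixed block. Let $e_x,e_y$ be the unit velocities at the ends of the geodesic from $x$ to $y$.

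\begin{lem}\label{lem:blocks}
For almost every $(x,y)$, the following hold.
\begin{enumerate}[(i)]
\item $\Hess d$ vanishes on the plane spanned by $(e_x,0)$ and $(0,e_y)$.
\item $M$ restricts to a map $e_y^\perp\to e_x^\perp$ with $|\det M|=1/A(x,y)$. In particular, $L(x,y)=L(y,x)$.
\item $\Tr B_y=\partial_r\log A(x,y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) holds because $d$ is affine when both points move along the geodesic. Part (iii) is (P2).

For (ii), work in a product of two Perelman charts, where $d$ is a difference of convex functions. Its differential is approximately differentiable almost everywhere, with derivative equal to its Hessian. The mixed block is unaffected by separate changes of coordinates in the two factors. By slicing, for almost every $x$ the map $y\mapsto e_x=-\nabla_xd(x,y)$ has approximate differential $-M$ almost everywhere.

Since $|e_x|=1$, the range of $M$ lies in $e_x^\perp$. By symmetry, $Me_y=0$. Hence $\log_xy=re_x$ has approximate Jacobian $r^k|\det M|$. This is positive because $\log_x$ has a Lipschitz inverse, and the area formula gives $A=1/|\det M|$.
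\end{proof}

For $\lambda,\lambda'>0$, define
\[
\T(x,y;\lambda,\lambda'):=\min_P\sum_{j=1}^k\Hess d\,(\lambda e_j,\lambda'Pe_j).
\]
Here $e_1,\dots,e_k$ is an orthonormal basis of $e_x^\perp$, the minimum is over linear isometries $P:e_x^\perp\to e_y^\perp$, and $\Hess d$ is regarded as a quadratic form. Choosing $P$ from the polar decomposition of $M$, and applying the arithmetic-geometric mean inequality to the singular values of $M$, we get
\begin{equation}\label{eq:T}
\T(x,y;\lambda,\lambda')\le\lambda^2\Tr B_x+\lambda'^2\Tr B_y-2k\lambda\lambda'A(x,y)^{-1/k}.
\end{equation}
If $z$ lies between $x$ and $y$, and $d$ has a Hessian at the three pairs, then
\begin{equation}\label{eq:sub}
\T(x,y;\lambda,\lambda'')\le\T(x,z;\lambda,\lambda')+\T(z,y;\lambda',\lambda'').
\end{equation}
To see this, expand $d(x',y')\le d(x',z')+d(z',y')$ to second order. The terms of order zero and one cancel exactly, and the two optimal isometries can be composed.

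By measure contraction and Fubini's theorem, any property of almost all pairs is inherited along almost every geodesic $\gamma:[0,T]\to X$. That is, it holds at $(\gamma_s,\gamma_t)$, $(\gamma_0,\gamma_t)$ and $(\gamma_s,\gamma_T)$ for almost all $s<t$. We call $\gamma$ \emph{typical} if this is so for the properties used below, and if these properties hold at its pair of endpoints. We write $L(s,t)=L(\gamma_s,\gamma_t)$.

Let $\lambda$ be a positive solution of $\ddot\lambda+\kappa\lambda=0$ on $[0,T]$, and define the deficit
\[
\DD(s,t):=k\big[\lambda\dot\lambda\big]_s^t-\T(\gamma_s,\gamma_t;\lambda_s,\lambda_t).
\]
The factor $3$ comes from the next lemma.

\begin{lem}\label{lem:three}
Let $\gamma$ be typical, and let $0\le\chi\le\lambda^2$ have compact support in $(0,T)$. Then, for almost every small $\varepsilon>0$,
\[
\frac3{\varepsilon^2}\int\chi(s)\big(L(s,s+\varepsilon)+L(s-\varepsilon,s)\big)\,ds\le(1+O(\varepsilon))\,\DD(0,T).
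\]
\end{lem}

\begin{proof}
Put $r=t-s$. By Lemma \ref{lem:blocks} and \eqref{eq:L},
\[
\Tr B_{\gamma_t}=k\frac{\cs r}{\sn r}-\partial_tL,\qquad \Tr B_{\gamma_s}=k\frac{\cs r}{\sn r}+\partial_sL,\qquad A^{-1/k}\ge\frac{1+L/k}{\sn r}.
\]
Also $[\lambda\dot\lambda]_s^t=\big((\lambda_s^2+\lambda_t^2)\cs r-2\lambda_s\lambda_t\big)/\sn r$. So \eqref{eq:T} gives
\[
\DD(s,t)\ge\lambda_t^2\,\partial_tL-\lambda_s^2\,\partial_sL+\frac{2\lambda_s\lambda_t}{\sn r}L .
\]
All three terms are nonnegative. Hence $\DD\ge0$, and for small $r$,
\begin{equation}\label{eq:def}
(1+O(r))\,\DD(s,t)\ge\lambda_s^2\Big(\partial_tL+\frac Lr\Big)+\lambda_t^2\Big(-\partial_sL+\frac Lr\Big).
\end{equation}
By \eqref{eq:sub}, the deficit is superadditive. Partition $[0,T]$ by a grid of mesh $r$ and average over the position of the grid. For almost every $r$, this gives
\[
r^2\,\DD(0,T)\ge r\int_0^{T-r}\DD(s,s+r)\,ds .
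\]
Insert \eqref{eq:def} and integrate over $0<r<\varepsilon$. In the first term hold $s$ fixed, and in the second hold $t$ fixed. We obtain
\[
(1+O(\varepsilon))\frac{\varepsilon^3}3\DD(0,T)\ge\int\chi(s)\int_0^\varepsilon\partial_r\big(rL(s,s+r)+rL(s-r,s)\big)\,dr\,ds .
\]
The inner integral equals $\varepsilon\big(L(s,s+\varepsilon)+L(s-\varepsilon,s)\big)$.
\end{proof}

\begin{lem}\label{lem:lip}
The function $w$ has a locally Lipschitz representative on an open set containing all regular points.
\end{lem}

\begin{proof}
Let $z_0$ be regular. By \cite{BGP}, there are $r_0>0$ and a ball around $z_0$ in which every point is the origin of $2m$ geodesics of length $2r_0$, with directions as close as we wish to an orthonormal frame and its negative. The bracket in \eqref{eq:point} is positive for almost every $y$. By continuity of $\log_x$, it is nonnegative for all $y\in R_x$. Applying this at distance $r_0$ along the $2m$ geodesics bounds $|h|$ almost everywhere on the ball.

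By \eqref{eq:point} and the symmetry of $L$, there is therefore a constant $\Lambda$ with
\begin{equation}\label{eq:osc}
|w(x)-w(y)|\le L(x,y)+\Lambda\,d(x,y)
\end{equation}
for almost all $x,y$ near $z_0$. Let $\gamma$ be a typical geodesic near $z_0$, and let $I$ be a compact interval in $(0,T)$. Lemma \ref{lem:three} and \eqref{eq:osc} give
\[
\int_I|w(\gamma_{s+\varepsilon})-w(\gamma_s)|\,ds\le\Lambda\varepsilon|I|+O(\varepsilon^2)
\]
for almost every small $\varepsilon$. Thus $w\circ\gamma$ agrees almost everywhere with a $\Lambda$-Lipschitz function.

The limits of this function at the endpoints are $w(\gamma_0)$ and $w(\gamma_T)$. This follows from \eqref{eq:osc}, because $L(0,t)\to0$ as $t\to0$, and likewise at $T$. So $|w(x)-w(y)|\le\Lambda d(x,y)$ for almost all $x,y$ near $z_0$.
\end{proof}

From now on we use this representative.

\begin{prop}\label{prop:two}
For almost every $(x,y)$, with geodesic $\gamma:[0,T]\to X$, and for every positive solution $\lambda$ of $\ddot\lambda+\kappa\lambda=0$ on $[0,T]$,
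\[
\T(x,y;\lambda_0,\lambda_T)\le\Big[(k+3q)\lambda\dot\lambda-3\lambda^2(w\circ\gamma)'\Big]_0^T .
\]
\end{prop}

\begin{proof}
We may assume that $\gamma$ is typical, and that $x,y$ are regular points at which $w$ is differentiable. Then $\gamma$ consists of regular points, so $w$ and $u$ are Lipschitz along it. We regard them as functions on $[0,T]$.

Apply \eqref{eq:point} at $\gamma_s$ in the two directions of $\gamma$ and add. The terms containing $h$ cancel. Since $1-e^{-L/q}\le L/q$, we get
\[
u(s+\varepsilon)+u(s-\varepsilon)-2u(s)\cs\varepsilon\le\frac{u(s)+O(\varepsilon)}q\big(L(s,s+\varepsilon)+L(s-\varepsilon,s)\big).
\]
Let $0\le\chi\le\lambda^2$ be Lipschitz with compact support in $(0,T)$. Multiply by $3q\chi(s)/(\varepsilon^2u(s))$, integrate, and let $\varepsilon\to0$. By Lemma \ref{lem:three},
\[
\DD(0,T)\ge3q\int\big(-(\chi/u)'u'+\kappa\chi\big)=3\int\Big(-\chi'w'+\frac{\chi\,w'^2}q+q\kappa\chi\Big).
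\]
Take $\chi$ to be $\lambda^2$ times a piecewise linear cutoff that rises on $[\eta,2\eta]$ and falls on $[T-2\eta,T-\eta]$. Let $\eta\to0$. Since $w$ is differentiable at the endpoints,
\begin{align*}
\DD(0,T)&\ge3\big[\lambda^2w'\big]_0^T+3\int_0^T\Big(\frac{\lambda^2w'^2}q-2\lambda\dot\lambda w'+q\kappa\lambda^2\Big)\\
&\ge3\big[\lambda^2w'\big]_0^T-3q\int_0^T\big(\dot\lambda^2-\kappa\lambda^2\big).
\end{align*}
The last integral equals $[\lambda\dot\lambda]_0^T$. The claim now follows from the definition of $\DD$.
\end{proof}

\subsection{From typical geodesics to rays}

\begin{prop}\label{prop:ray}
Let $\phi$ be $1$-Lipschitz, and let $J$ be the densities of $\m$ on its rays. In the interior of almost every ray, $J\rho^3$ is positive and locally Lipschitz, and it satisfies \eqref{eq:needle} with $N=m+3q$ and $K=(k+3q)\kappa$.
\end{prop}

\begin{proof}
The interior of almost every ray consists of regular points. So the first assertion follows from Lemma \ref{lem:lip}.

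For the second, it suffices to fix rationals $c<c'$ and to work in $\{c<\phi<c'\}$, on rays along which $\phi$ takes both values. Set
\[
\phi^+:=c+d(\cdot,\{\phi\le c\}),\qquad\phi^-:=c'-d(\cdot,\{\phi\ge c'\}).
\]
In this region $\phi^+$ and $-\phi^-$ are locally semiconcave. Moreover $\phi^-\le\phi\le\phi^+$, with equality on our rays. These rays are thus pieces of rays of $\phi^\pm$, and their densities agree up to constant factors. By (P2), $(\log J)'=\Delta\phi^+=\Delta\phi^-$ almost everywhere on them.

Hence, at almost every point of almost every such ray $\gamma$,
\[
H:=\big(\log(J\rho^3)\big)'=H^+=H^-,\qquad\text{where } H^\pm:=\Delta\phi^\pm+3\ip{\nabla w}{\nabla\phi^\pm},
\]
and the functions $H^\pm$ are approximately continuous there. Let $x=\gamma_s$ and $y=\gamma_t$ be two such points, with $s<t$. Let $\lambda$ be a positive solution of $\ddot\lambda+\kappa\lambda=0$ on $[s,t]$. We claim that
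\begin{equation}\label{eq:ric}
\big[\lambda^2H\big]_s^t\le(k+3q)\big[\lambda\dot\lambda\big]_s^t .
\end{equation}

Near $z_0:=(x,y)\in X\times X$, the function
\[
F(x',y'):=d(x',y')+\phi^+(x')-\phi^-(y')
\]
is semiconcave and nonnegative, and $F(z_0)=0$. Fix $\varepsilon>0$. Let $G$ be the minimum of $F+\frac\varepsilon2d^2(\cdot,z_0)$ and a sufficiently small positive constant near $z_0$, extended by that constant elsewhere. Then (P4) applies to $G$.

For $d(z,z_0)\le r$, every minimizer of $G+\frac\varepsilon2d^2(\cdot,z)$ lies within $2r$ of $z_0$. By (P4), these minimizers fill a set of measure at least $c_\varepsilon r^{2m}$, with $c_\varepsilon>0$ independent of small $r$. For small $r$ we can therefore choose a minimizer $(x',y')$ such that:
\begin{itemize}
\item $d$, $\phi^+$ and $\phi^-$ have Hessians at $(x',y')$, $x'$ and $y'$, respectively;
\item Lemma \ref{lem:blocks} and Proposition \ref{prop:two} hold at $(x',y')$;
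\item $|H^+(x')-H^+(x)|+|H^-(y')-H^-(y)|\le\varepsilon$.
\end{itemize}
By minimality and Toponogov's theorem, $|\nabla F|\le3\varepsilon r$ and $\Hess F\succeq-3\varepsilon\,\mathrm{Id}$ at $(x',y')$. The first bound says that $e_{x'}=\nabla\phi^+(x')+O(\varepsilon r)$ and $e_{y'}=\nabla\phi^-(y')+O(\varepsilon r)$.

Put $t':=s+d(x',y')$. Sum the second bound over the vector $(\lambda_se_{x'},\lambda_{t'}e_{y'})$ and the $k$ vectors that realize $\T(x',y';\lambda_s,\lambda_{t'})$. By Lemma \ref{lem:blocks}(i),
\[
\lambda_{t'}^2\Delta\phi^-(y')-\lambda_s^2\Delta\phi^+(x')\le\T(x',y';\lambda_s,\lambda_{t'})+O(\varepsilon).
\]
Proposition \ref{prop:two} turns this into
\[
\lambda_{t'}^2H^-(y')-\lambda_s^2H^+(x')\le(k+3q)\big[\lambda\dot\lambda\big]_s^{t'}+O(\varepsilon).
\]
Letting $r\to0$ and then $\varepsilon\to0$ proves \eqref{eq:ric}.

Finally, let $g:=(J\rho^3)^{1/(k+3q)}$. In \eqref{eq:ric}, choose $\lambda$ with $\lambda_s=g(s)$ and $\dot\lambda_s=g'(s)$. The terms at $s$ cancel, leaving $g'/g\le\dot\lambda/\lambda$ at almost every $t>s$ close to $s$. So, for almost every $s$ and all small $\varepsilon>0$, locally uniformly in $s$,
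\[
g(s+\varepsilon)\le g(s)\cs\varepsilon+g'(s)\sn\varepsilon .
\]
Integrating against a nonnegative test function and letting $\varepsilon\to0$ gives $g''+\kappa g\le0$. This is the required inequality.
\end{proof}

\subsection{Main result}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:gain}]
Suppose that $(X,d,\m)$ satisfies $\CD(K_0,m)$. By Theorem \ref{thm:known}, the value $K_0=k\kappa$ is always allowed. On a ray of a $1$-Lipschitz function, put $\ell_p:=\log(J\rho^p)$, so that
\[
\ell_p=\big(1-\tfrac p3\big)\ell_0+\tfrac p3\ell_3 .
\]
Apply (P1) to $\ell_0$ and Proposition \ref{prop:ray} to $\ell_3$. The function $(x,y)\mapsto x^2/y$ is convex for $y>0$, so for $p\in[0,3]$,
\begin{equation}\label{eq:final}
\ell_p''+\frac{(\ell_p')^2}{k+pq}\le-\big(1-\tfrac p3\big)K_0-\tfrac p3(k+3q)\kappa .
\end{equation}
Take $\phi=d(o,\cdot)$ with $o$ regular. Then \eqref{eq:final} gives a Bishop--Gromov inequality for $\rho^p\m$ centered at $o$. Since $\rho$ is bounded near $o$, the measure $\rho^p\m$ is locally finite, and (P3) applies.

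With $K_0=k\kappa$, the right-hand side of \eqref{eq:final} is $-(k+pq)\kappa$. This proves Theorem \ref{thm:main}. With $p=1$ and general $K_0$, we get the first part of Corollary \ref{cor:gain}. If $K>0$, then $X$ is compact and $\lambda_1(X,d,\mu)\ge nK/(n-1)$ by the Lichnerowicz inequality \cite{EKS}. Finally, $\lambda_1(M_i)\to\lambda_1(X,d,\mu)$ by \cite{CC}.
\end{proof}

\section{The volume of a smooth collapsed limit}\label{sec:vol}

\begin{proof}[Proof of Theorem \ref{thm:vol}]
All points of $X$ are regular. By Lemma \ref{lem:lip} and its proof, $\rho$ is positive and continuous, and $h$ is essentially bounded. So \eqref{eq:point} extends by continuity to every $x$, with some vector $h(x)$, and to every $y\neq x$ outside the cut locus of $x$.

Let $x$ be a minimum point of $\rho$. Since $L(x,y)=O(r^2)$, the first-order terms of \eqref{eq:point} give $\ip{h(x)}e\ge0$ for all $e$. Hence $h(x)=0$, and
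\begin{equation}\label{eq:hopf}
A(x,y)\le\frac{\rho(x)}{\rho(y)}\sin^{m-1}r\,(\cos r)_+^q\le\sin^{m-1}r\,(\cos r)_+^q .
\end{equation}
Integrating in polar coordinates,
\[
\vol(X)\le\vol(S^{m-1})\int_0^{\pi/2}\sin^{m-1}r\,\cos^qr\,dr=\frac{\vol(S^{m+q})}{\vol(S^q)} .
\]
The integral decreases in $q$, which gives the second inequality of the theorem.

Suppose that the first inequality is an equality. Then $\rho$ is constant by \eqref{eq:hopf}, so \eqref{eq:hopf} holds at every $x$, again with equality. Thus every geodesic minimizes up to length $\pi/2$, and $A=\sin^{m-1}r\cos^qr$. In particular, $X$ is a harmonic manifold.

Every geodesic has a conjugate point at $\pi/2$. So the universal cover has volume at most $\vol(X)$, and $X$ is simply connected. By Szab\'o's theorem \cite{Sz}, a compact simply connected harmonic manifold is a rank one symmetric space.
\end{proof}

\end{document}
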